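\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\ex}{\mathbf e}
\newcommand{\eps}{\varepsilon}

\title[Rational points on ellipsoids]{Rational points on ellipsoids:\\ a doubly logarithmic error term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count rational points of height at most $T$ on an arbitrary rational ellipsoid of dimension $d\ge2$. For $d=2,3$ the error term is $O(T^{d-1}(\log\log T)^2\log\log\log T)$, and a power of $\log\log T$ is necessary. For $d\ge4$ its exact order is $T^{d-1}$, and we find the second term of the asymptotic formula. The main tool is an elementary estimate for sawtooth sums with multiplicative coefficients. It also replaces Walfisz's factor $(\log x)^{2/3}$ by $(\log\log x)^{2+o(1)}$ in the error terms for Euler's function, the sum of divisors and the four-dimensional ball.
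\end{abstract}

\maketitle

\section{Introduction}

Let $Q$ be a positive definite quadratic form with rational coefficients in $d+1\ge3$ variables. The \emph{height} of a point of $\mathbb Q^{d+1}$ is the least common denominator of its coordinates. Let $N_Q(T)$ be the number of rational points of height at most $T$ on the ellipsoid $Q=1$. We study the error term
\[
\Delta_Q(T)=N_Q(T)-c_QT^d ,
\]
where $c_Q$ is the leading constant.

\subsection*{Previous results}
For integral forms of level $4$ times an odd squarefree number, Burrin and Gr\"obner \cite{BG} proved $\Delta_Q(T)\ll T^{d-d/(d+1)+\eps}$. For the unit sphere, Kelmer \cite{Ke} improved this to
\[
\Delta_Q(T)\ll
\begin{cases}
T(\log T)^3,& d=2,\\
T^{d-1}\log T,& d=3,\text{ or $d\ge4$ even},\\
T^{d-1},& d\ge5\text{ odd}.
\end{cases}
\]
He explains that his method extends to the ellipsoids of \cite{BG} when $d\ge3$, with one more logarithm if $d=3$, but not when $d=2$.

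Put $\psi(u)=u-\lfloor u\rfloor-\frac12$. For $d=2,3$ the problem leads to the sums
\begin{equation}\label{eq:saw}
\sum_{m\le x}\frac{f(m)}m\,\psi\Big(\frac xm\Big)
\end{equation}
with $f$ multiplicative and $|f|\le1$. The trivial bound is $O(\log x)$. To our knowledge, the best previous bounds are $O((\log x)^{2/3})$ for $f=1$, due to Walfisz \cite{Wa}, and $O((\log x)^{2/3}(\log\log x)^{1/3})$ for $f=\mu$, due to Liu \cite{Li}. Suzuki \cite{Su} extended Liu's result to a class of multiplicative functions. These bounds rest on the Vinogradov--Korobov method. Applied to our problem they would give at best $\Delta_Q(T)\ll T^{d-1}(\log T)^{2/3}$.

\subsection*{New results}
For $x\ge100$ put
\[
\cL(x)=(\log\log x)^2\log\log\log x .
\]
As usual, $F=\Omega(G)$ means that $F$ is not $o(G)$.

\begin{theorem}\label{thm:main}
Let $Q$ be any positive definite rational quadratic form in $d+1\ge3$ variables such that $Q=1$ has a rational solution. There is a constant $c_Q>0$ for which the following hold.
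\begin{enumerate}
\item If $d=2$ or $3$, then
\[
\Delta_Q(T)\ll_Q T^{d-1}\cL(T)\qquad\text{and}\qquad
\Delta_Q(T)=\Omega\big(T^{d-1}(\log\log T)^{1/2}\big).
\]
If $d=3$ and $\det Q$ is a square, then $\Delta_Q(T)=\Omega(T^2\log\log T)$.
\item If $d\ge4$, then $\Delta_Q(T)\ll_QT^{d-1}$ and $\Delta_Q(T)=\Omega(T^{d-1})$. More precisely,
\[
\Delta_Q(T)=-T^{d-1}\sum_{m=1}^\infty h(m)\,\psi(T/m)+O_{Q,\eps}(T^{d-3/2+\eps}),
\]
where $h(m)\ll_Q m^{-\lfloor d/2\rfloor}$ is defined by local densities in \S\ref{sec:genus}.
\end{enumerate}
\end{theorem}

The upper bounds improve on Kelmer's for $d=2,3$ and for all even $d\ge 4$, already for the sphere. For odd $d\ge5$ the new features are the second term and the absence of any condition on the level. The exact power of $\log\log T$ for $d=2,3$ remains open.

The main work lies in the following estimate for \eqref{eq:saw}.

\begin{theorem}\label{thm:saw}
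Let $f$ be a complex multiplicative function with $|f|\le1$. For $x\ge100$ and $\alpha\in\R$,
\[
\sum_{m\le x}\frac{f(m)}m\,\psi\Big(\frac xm+\alpha\Big)\ll\cL(x),
\]
with an absolute implied constant.
\end{theorem}

\begin{corollary}\label{cor}
Let $\varphi$ be Euler's function, $\sigma$ the sum of divisors, and $r_4(n)$ the number of representations of $n$ as a sum of four squares. Each of
\[
\sum_{n\le x}\varphi(n)-\frac{3x^2}{\pi^2},\qquad
\sum_{n\le x}\sigma(n)-\frac{\pi^2x^2}{12},\qquad
\sum_{n\le x}r_4(n)-\frac{\pi^2x^2}{2}
\]
is $O(x\cL(x))$.
\end{corollary}

This improves the bounds of \cite{Wa,Li}. Montgomery \cite{Mo} proved that the first difference is $\Omega(x\sqrt{\log\log x})$ and conjectured that it is $O(x\log\log x)$.

\subsection*{The method}
We write $m=apb$, where $a$ has only small prime factors, $p$ is a prime and $b$ is large. The sum over $a$ is a periodic function $F$ evaluated at $x/(pb)$. Over a full period, $F$ has small moments of high order (Lemma \ref{lem:moment}). A positive integer up to $x$ has $O(\log x)$ prime factors. This shows that, to any small modulus, the points $x/(pb)$ are evenly distributed up to a power of $\log x$ (Lemma \ref{lem:transfer}). That loss disappears when we take the root of a moment of order $\log\log x$. The period of $F$ is far too large for this argument, so we first write $F$ as an average of functions of small period, by sampling the primes at random (Proposition \ref{prop:key}).

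Several ingredients have known sources. Lemma \ref{lem:moment} follows the usual inductive proof of Bonami's inequality \cite{Bo}. The count of coincidences in Lemma \ref{lem:transfer} is the one in Gallagher's larger sieve \cite{Ga}. The sampling is in the spirit of Maurey's empirical method. Weak equidistribution is also combined with concentration of measure in Tao's entropy decrement argument \cite{Ta}. The use of theta series and of their Shimura and symmetric square lifts follows \cite{BG,Ke}.

\section{Proof of Theorem \ref{thm:saw}}

In this section all implied constants are absolute, and we may assume that $x$ is large. The letters $p,q$ denote primes, $\Pi(z)=\prod_{q\le z}q$ and $\ex(u)=e^{2\pi iu}$. Put
\[
L=\log x,\qquad t=\lceil\log L\rceil,\qquad\text{so that}\quad L^{1/t}\le e .
\]
For a periodic function $G$, let $\|G\|_r^r$ be the mean of $|G|^r$ over a period. This norm is unchanged by dilating the variable.

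Let $\cG$ be the set of real trigonometric polynomials
\[
g(u)=\sum_{0<|j|\le L^2}\hat g(j)\ex(ju)\qquad\text{with}\qquad\int_0^1|g'(u)|\,du\le1 .
\]
Such a $g$ has mean zero and $|\hat g(j)|\le1/(2\pi|j|)$. Hence
\begin{equation}\label{eq:g}
|g|\le1,\qquad |g'|\le2L^2,\qquad\sum_j|\hat g(j)|\le t .
\end{equation}

\subsection{Moments over a full period}
We use a standard inequality. If $X,Y$ are bounded real functions on a probability space, $r\ge2$ is an even integer and $\int X^{r-1}Y=0$, then
\begin{equation}\label{eq:smooth}
\|X+Y\|_r^2\le\|X\|_r^2+(r-1)\|Y\|_r^2 .
\end{equation}
To prove it, let $\Phi(s)=\int(X+sY)^r$. If $\Phi$ has a real zero, the hypothesis forces $X=0$ almost everywhere, and \eqref{eq:smooth} is trivial. Otherwise $\Phi^{2/r}$ is smooth, its derivative vanishes at $0$, and H\"older's inequality gives
\[
(\Phi^{2/r})''\le 2(r-1)\Phi^{2/r-1}\int(X+sY)^{r-2}Y^2\le2(r-1)\|Y\|_r^2 .
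\]
Taylor's formula now gives \eqref{eq:smooth}.

\begin{lemma}\label{lem:moment}
Let $n$ be squarefree. For $q\mid n$ let $1/q\le\gamma_q\le1$, and put $\gamma(a)=\prod_{q\mid a}\gamma_q$. If
\[
G(\xi)=\sum_{a\mid n}\gamma(a)\,g_a(\xi/a)\qquad\text{with all }g_a\in\cG,
\]
then $\|G\|_{2t}\le\prod_{q\mid n}\min(1+\gamma_q,\ 1+4t\gamma_q^2)$.
\end{lemma}

\begin{proof}
We use induction on the number of prime factors of $n$. The case $n=1$ follows from \eqref{eq:g}. Let $n=n'q$, and let $M$ be the asserted bound for $n'$. Separating the $a$ divisible by $q$, we write
\[
G(\xi)=G_0(\xi)+\gamma_qG_1(\xi/q),
\]
where $G_0,G_1$ are sums of the given type for $n'$. Thus $\|G\|_{2t}\le(1+\gamma_q)M$.

For $a\mid n'$ put $\tilde g_a(u)=\sum_{i=0}^{q-1}g_{aq}((u+i)/q)$. Its Fourier coefficients are $q\hat g_{aq}(qj)$, and $\int_0^1|\tilde g_a'|\le\int_0^1|g_{aq}'|$. So $\tilde g_a\in\cG$. Since $n'/a$ is prime to $q$,
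\[
\sum_{i=0}^{q-1}G_1\Big(\frac{\xi+in'}q\Big)=G_2(\xi),\qquad\text{where}\quad G_2(\xi)=\sum_{a\mid n'}\gamma(a)\tilde g_a(\xi/a).
\]
By induction $\|G_2\|_{2t}\le M$. Write $G=X+Y$ with
\[
X(\xi)=G_0(\xi)+\frac{\gamma_q}qG_2(\xi),\qquad Y(\xi)=\gamma_qG_1(\xi/q)-\frac{\gamma_q}qG_2(\xi).
\]
The function $X$ has period $n'$, and $\sum_{i=0}^{q-1}Y(\xi+in')=0$. Hence $X^{2t-1}Y$ has mean zero. Also $\|X\|_{2t}\le(1+\gamma_q^2)M$ and $\|Y\|_{2t}\le2\gamma_qM$. By \eqref{eq:smooth},
\[
\|G\|_{2t}^2\le\big((1+\gamma_q^2)^2+4(2t-1)\gamma_q^2\big)M^2\le(1+8t\gamma_q^2)M^2\le(1+4t\gamma_q^2)^2M^2 .\qedhere
\]
\end{proof}

\subsection{From a full period to the points $x/(pb)$}
Given integers $B\ge1$ and $P\ge3$, put $N_b=\lfloor x/b\rfloor$ and
\[
[G]=\Big(\frac1{BP}\sum_{B\le b<2B}\ \sum_{P<p\le2P}|G(N_b/p)|^t\Big)^{1/t}.
\]
Here $b$ runs over integers and $p$ over primes. This is a seminorm, and $[G]\le\sup|G|$.

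\begin{lemma}\label{lem:transfer}
Let $n$ be a positive integer with $nP\le\min(B,x/B)$. Let
\[
G(\xi)=\sum_{|j|\le L^2n}\hat G(j)\ex(j\xi/n)
\]
be real-valued, with $\sum_j|\hat G(j)|\le\Lambda$. Then $[G]\ll\|G\|_{2t}+\Lambda P^{-1/(2t)}$.
\end{lemma}

\begin{proof}
For $B\le b<2B$ the numbers $x/b$ are spaced at least $x/(4B^2)$ apart. So any given integer equals $N_b$ for at most $\rho B$ values of $b$, where
\[
\rho=\frac1B+\frac{4B}x\le\frac5{nP}.
\]
Let $\nu(v)$ be the proportion of $b$ with $N_b\equiv v\pmod n$, and $\nu_p(v)$ the proportion with $N_b\equiv v\pmod{np}$. Since $G$ has period $n$,
\[
[G]^t=\frac1P\sum_p\sum_{v\bmod np}\nu_p(v)\,|G(v/p)|^t .
\]
We omit the classes with $\nu(v)=0$, which contribute nothing. By Cauchy--Schwarz, $[G]^{2t}\le\Sigma_1\Sigma_2$, where
\[
\Sigma_1=\sum_p\sum_{v\bmod np}\frac{\nu_p(v)^2}{\nu(v)},\qquad
\Sigma_2=\frac1{P^2}\sum_p\sum_{v\bmod np}\nu(v)\,G(v/p)^{2t}.
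\]

Expanding the square gives
\[
\Sigma_1=\sum_{c\bmod n}\frac1{\nu(c)B^2}\sum_{\substack{b,b'\\N_b\equiv N_{b'}\equiv c\ (n)}}\#\{P<p\le2P:\ np\mid N_b-N_{b'}\}.
\]
For each $c$ there are $\nu(c)^2B^2$ pairs $(b,b')$. If $N_b\ne N_{b'}$, at most $L$ primes are counted, because $|N_b-N_{b'}|\le x$. At most $\nu(c)\rho B^2$ pairs have $N_b=N_{b'}$, and for these at most $P$ primes are counted. Hence
\[
\Sigma_1\le\sum_{c\bmod n}\big(\nu(c)L+\rho P\big)\le L+5 .
\]

Next write $G(\xi)^{2t}=\sum_{|j|\le2tL^2n}\beta_j\ex(j\xi/n)$. Then $\beta_0=\|G\|_{2t}^{2t}$ and $\sum_j|\beta_j|\le\Lambda^{2t}$. For every integer $c$,
\[
\sum_{u\bmod p}G\Big(\frac{c+nu}p\Big)^{2t}=p\sum_{j:\ p\mid j}\beta_j\ex\Big(\frac{jc}{np}\Big)\le2P\Big(\beta_0+\sum_{j\ne0,\ p\mid j}|\beta_j|\Big).
\]
Each nonzero $j$ here is divisible by at most $\log(2tL^2n)\le2L$ primes $p>P$. Summing over $p$, and then over $c$ with the weights $\nu(c)$, we get
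\[
\Sigma_2\le2\|G\|_{2t}^{2t}+4L\Lambda^{2t}/P .
\]
Take $2t$-th roots of $\Sigma_1\Sigma_2$ and use $L^{1/t}\le e$.
\end{proof}

\subsection{Reducing the period}

\begin{proposition}\label{prop:key}
There is an absolute constant $K\ge1$ with the following property. Let $B,P$ be positive integers and $z$ a real number with
\begin{equation}\label{eq:hyp}
2\le z\le P,\qquad P\ge t^{4t},\qquad Pz^{Kt}\le\min(B,x/B).
\end{equation}
Let $g\in\cG$, let $c_a$ be complex numbers with $|c_a|\le1$, and put
\[
F(\xi)=\sum_{a\mid\Pi(z)}\frac{c_a}a\,g(\xi/a).
\]
Then
\[
\Big(\sum_{B\le b<2B}\ \sum_{P<p\le2P}\frac1{pb}\Big|F\Big(\frac x{pb}\Big)\Big|^t\Big)^{1/t}\ll\log t .
\]
\end{proposition}

\begin{proof}
We may assume that the $c_a$ are real. By \eqref{eq:g} we have $|F'|\le4L^2\le P$, so $|F(x/(pb))-F(N_b/p)|\le1$. It therefore suffices to prove $[F]\ll\log t$.

For $q\le z$ put
\[
u_q=\frac{\log q}{\log z},\qquad\gamma_q=\max\Big(\frac1q,\frac{\sqrt{u_q}}t\Big),\qquad\pi_q=\frac1{q\gamma_q}.
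\]
Then $1/q\le\gamma_q\le1$ and $0<\pi_q\le1$. Mertens' estimates, partial summation and $z\le x$ give
\begin{equation}\label{eq:mertens}
\sum_{q\le z}\frac{\sqrt{u_q}}q\ll1,\qquad\sum_{q\le z}\frac1q\ll t .
\end{equation}
Select each prime $q\le z$ independently with probability $\pi_q$, and let $n$ be the product of the selected primes. Put
\[
F_n(\xi)=\sum_{a\mid n}\gamma(a)\,c_a\,g(\xi/a),\qquad W=\prod_{q\mid n}(1+\gamma_q).
\]
A given $a\mid\Pi(z)$ divides $n$ with probability $1/(a\gamma(a))$. Thus $F=\E F_n$, and so $[F]\le\E[F_n]$.

If $n\le z^{Kt}$, then Lemma \ref{lem:transfer} applies to $F_n$ with $\Lambda=tW$, by \eqref{eq:g} and \eqref{eq:hyp}. For larger $n$ we use $[F_n]\le W$. This gives
\begin{equation}\label{eq:three}
[F]\ll\E\|F_n\|_{2t}+tP^{-1/(2t)}\,\E W+\E\big(W\,\mathbf 1_{n>z^{Kt}}\big).
\end{equation}

For $q\le t$ we have $\gamma_q=1/q$. By Lemma \ref{lem:moment} and \eqref{eq:mertens}, the first term of \eqref{eq:three} is at most
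\[
\prod_{q\le t}\Big(1+\frac1q\Big)\prod_{t<q\le z}\Big(1+\frac{4t\gamma_q}q\Big)
\ll(\log t)\exp\Big(4t\sum_{q>t}\frac1{q^2}+4\sum_{q\le z}\frac{\sqrt{u_q}}q\Big)\ll\log t .
\]

Next, $\E W=\prod_{q\le z}(1+1/q)\ll\log P$. The function $tP^{-1/(2t)}\log P$ decreases for $\log P\ge2t$, and equals $4\log t$ at $P=t^{4t}$. So the second term is $O(\log t)$.

Finally, $\mathbf 1_{n>z^{Kt}}\le e^{-Kt}\prod_{q\mid n}e^{u_q}$. We have $\pi_q\le t/(q\sqrt{u_q})$ and $e^{u_q}-1\le2u_q$. So the third term is at most
\[
e^{-Kt}\prod_{q\le z}\Big(1+\pi_q(e^{u_q}-1)+\frac{e^{u_q}}q\Big)
\le\exp\Big(-Kt+2t\sum_{q\le z}\frac{\sqrt{u_q}}q+e\sum_{q\le z}\frac1q\Big).
\]
By \eqref{eq:mertens} this is at most $1$ if $K$ is a large enough absolute constant.
\end{proof}

\subsection{Factoring the variable of summation}

\begin{proposition}\label{prop:poly}
Let $f$ be multiplicative and supported on squarefree integers, with $|f|\le1$. For every $g\in\cG$,
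\[
\sum_{m\le x}\frac{f(m)}m\,g\Big(\frac xm\Big)\ll t^2\log t .
\]
\end{proposition}

\begin{proof}
Let $D_0=100Kt\log t$. The terms with $m\le e^{D_0}$ or $m>xe^{-D_0}$ contribute $O(t\log t)$. The remaining range is the disjoint union of the $O(t)$ intervals
\[
\big(e^D,\ \min(e^{2D},\sqrt x)\big],\qquad\big(\max(xe^{-2D},\sqrt x),\ xe^{-D}\big],
\]
where $D=2^iD_0<L/2$ and $i\ge0$. Fix one of them, $I=(M_1,M_2]$. Then
\[
e^D\le M_1<M_2\le xe^{-D},\qquad M_2/M_1\le e^D .
\]
It suffices to show that the sum over $I$ is $O(t\log t)$. Put
\[
w=2t^{4t},\qquad y=e^{D/10},\qquad z=y^{1/(Kt)}.
\]
Since $D\ge D_0$, we have $w<y$ and $t^{10}\le z\le y$.

We use the standard upper bound sieve \cite[Theorem 2.2]{HR}: if $\mathcal S$ is a set of primes not exceeding $X$, then $O(X\prod_{q\in\mathcal S}(1-1/q))$ integers up to $2X$ have no prime factor in $\mathcal S$. Summing over dyadic intervals, for $\mathcal S\subset[2,y]$ and $X\ge y$ we get
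\begin{equation}\label{eq:sieve}
\sum_{\substack{X<k\le Xe^{2D}\\ q\nmid k\text{ for all }q\in\mathcal S}}\frac1k\ll D\prod_{q\in\mathcal S}\Big(1-\frac1q\Big).
\end{equation}

\emph{Step 1: the factorization.} By \eqref{eq:sieve}, the $m\in I$ with no prime factor in $(w,y]$ contribute $O(D\log w/\log y)=O(t\log t)$. We discard them.

For a prime $p$ and an integer $b\ge1$, let $P$ and $B$ always denote the powers of $2$ with $P<p\le2P$ and $B\le b<2B$. Put $z_P=\min(z,P)$. Call $(p,b)$ \emph{admissible} if $w<p\le y$ and $b$ is squarefree with all its prime factors in $(z_P,p)\cup(y,\infty)$. The squarefree integers with a prime factor in $(w,y]$ are exactly the numbers
\[
m=apb,\qquad(p,b)\text{ admissible},\quad a\mid\Pi(z_P).
\]
This representation is unique: $p$ is the largest prime factor of $m$ not exceeding $y$, and $a=\gcd(m,\Pi(z_P))$. Also $f(m)=f(a)f(pb)$.

\emph{Step 2: separating the variables.} We have $aBP<m<4aBP$. So replacing the condition $m\in I$ by $aBP\in I$ affects only integers $m$ in $(M_1,4M_1)\cup(M_2,4M_2)$. It changes the sum by $O(1)$.

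Next we discard the terms with $a>e^{D/2}$. For these, $a^{1/\log z}>e^{5Kt}$. So they contribute at most
\[
\sum_{k\le x}\frac1k\cdot e^{-5Kt}\sum_{a\mid\Pi(z)}\frac{a^{1/\log z}}a
\ll Le^{-5Kt}\prod_{q\le z}\Big(1+\frac eq\Big)\ll L^4e^{-5Kt}\le1 .
\]
What remains is
\begin{equation}\label{eq:rest}
\sum_{(p,b)\in\cK}\frac{f(pb)}{pb}F_{B,P}\Big(\frac x{pb}\Big),\qquad
F_{B,P}(\xi)=\sum_{\substack{a\mid\Pi(z_P),\ a\le e^{D/2}\\aBP\in I}}\frac{f(a)}a\,g(\xi/a),
\end{equation}
where $\cK$ is the set of admissible pairs with $M_1e^{-D/2}<BP\le M_2$.

\emph{Step 3: the size of $\cK$.} We claim that
\begin{equation}\label{eq:mass}
\sum_{(p,b)\in\cK}\frac1{pb}\ll t .
\end{equation}
Every product $pb$ here lies in $(X,Xe^{2D}]$, where $X=M_1e^{-D/2}\ge y^5$. If $P\ge z$, then $pb$ has no prime factor up to $z$, and it determines $(p,b)$. By \eqref{eq:sieve} these pairs contribute $O(D/\log z)=O(t)$.

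If $P<z$, then $b$ has no prime factor in $[2,P]\cup(2P,y]$. For fixed $p$, \eqref{eq:sieve} with $X/p$ in place of $X$ gives $\sum_b1/b\ll D/\log y\ll1$. Since $\sum_{p\le y}1/p\ll t$, the claim follows.

\emph{Step 4: conclusion.} There are $O(L^2)$ pairs $(B,P)$ arising from $\cK$. Each satisfies
\[
t^{4t}<P<y,\qquad B>y^4,\qquad x/B\ge x/M_2\ge y^{10},\qquad Pz_P^{Kt}\le y^2 .
\]
So \eqref{eq:hyp} holds with $z_P$ in place of $z$. By H\"older's inequality, \eqref{eq:mass} and Proposition \ref{prop:key}, the absolute value of the sum in \eqref{eq:rest} is at most
\[
\Big(\sum_{\cK}\frac1{pb}\Big)^{1-1/t}\Big(\sum_{\cK}\frac1{pb}\Big|F_{B,P}\Big(\frac x{pb}\Big)\Big|^t\Big)^{1/t}\ll t\cdot L^{2/t}\log t\ll t\log t .\qedhere
\]
\end{proof}

\subsection{Completion of the proof}
Note that $t^2\log t\asymp\cL(x)$. Suppose first that $f$ is supported on squarefree integers. Let $H=\lfloor L^2\rfloor$, and let $k(v)=H^{-1}(\sin\pi Hv/\sin\pi v)^2$ be the Fej\'er kernel. It is nonnegative, has degree less than $H$ and mean $1$, and satisfies $k(v)\le\min(H,1/(Hv^2))$ for $|v|\le\frac12$.

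Let $\|u\|$ be the distance from $u$ to $\Z$, and put $\omega(u)=(1+H\|u\|)^{-1}$. The difference $|\psi(u)-\psi(u-v)|$ equals $|v|$ if $|v|<\|u\|$, and is always at most $1$. So, with convolution on $\R/\Z$, for every $u$ we have
\[
|\psi(u)-(\psi*k)(u)|\ll\frac{\log H}H+\omega(u).
\]
For $|v|\le1/(2H)$ we have $k(v)\gg H$ and $\omega(u-v)\gg\omega(u)$. Hence $\omega\ll\omega*k$.

Put $g_1=\psi*k$ and $g_2=\omega*k-\int_0^1\omega$. Since $\int_0^1\omega\ll(\log H)/H$, there is an absolute constant $C$ such that
\[
|\psi(u)-g_1(u)|\le C\big(g_2(u)+1/L\big)\qquad\text{for all }u.
\]
Both $\psi$ and $\omega$ have total variation at most $2$ on $\R/\Z$, and convolution with $k$ does not increase it. So $\frac12g_1(\cdot+\alpha)$ and $\frac12g_2(\cdot+\alpha)$ lie in $\cG$. Apply Proposition \ref{prop:poly} to the first with $f$, and to the second with $|f|$. The term $1/L$ contributes $O(1)$. This proves the theorem for such $f$.

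For general $f$, write $m=m_1m_2$ uniquely, with $m_1$ powerful, $m_2$ squarefree and $\gcd(m_1,m_2)=1$. For fixed $m_1$, apply the case just proved with $x/m_1$ in place of $x$ to the multiplicative function $m_2\mapsto\mu^2(m_2)f(m_2)\mathbf 1_{\gcd(m_1,m_2)=1}$. If $x/m_1$ is bounded, use the trivial estimate instead. In either case the sum over $m_2$ is $O(\cL(x))$. The sum of $1/m_1$ over powerful numbers converges, and Theorem \ref{thm:saw} follows.\qed

\section{Proof of Corollary \ref{cor}}

From now on $*$ is Dirichlet convolution. For $d\ge2$ and $X\ge1$, Euler--Maclaurin summation gives
\[
\sum_{n\le X}n^{d-1}=X^d/d-\psi(X)X^{d-1}+O_d(X^{d-2}).
\]
So for any arithmetic function $h$,
\begin{multline}\label{eq:EM}
\sum_{n\le T}n^{d-1}(1*h)(n)=\frac{T^d}d\sum_{m\le T}\frac{h(m)}m-T^{d-1}\sum_{m\le T}h(m)\psi\Big(\frac Tm\Big)\\
+O_d\Big(T^{d-2}\sum_{m\le T}m|h(m)|\Big).
\end{multline}
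Take $d=2$ and $h(m)=\mu(m)/m$ or $h(m)=1/m$. Completing the first sum on the right costs $O(T)$, and Theorem \ref{thm:saw} bounds the second. This gives the claims for $\varphi$ and $\sigma$. The claim for $r_4$ follows from Jacobi's formula $r_4(n)=8\sigma(n)-32\sigma(n/4)$, where $\sigma(n/4)=0$ if $4\nmid n$.\qed

\section{Proof of Theorem \ref{thm:main}}

Implied constants may now depend on $Q$ and $\eps$. Choose an integer $\tau\ge1$ such that $\tau Q(v)=v^{\mathsf T}Av$ with $A$ an integral symmetric matrix. Let $r(n)$ be the number of $v\in\Z^{d+1}$ with $v^{\mathsf T}Av=\tau n^2$. It counts the points of the ellipsoid whose height divides $n$. So the number of points of height exactly $n$ is $r^*(n)=(\mu*r)(n)$.

We use Siegel's theorem \cite{Si} in the following form. For $M\ge1$,
\begin{equation}\label{eq:siegel}
\#\{v\in\Z^{d+1}:v^{\mathsf T}Av=M\}=C_AM^{(d-1)/2}\prod_p\delta_p(M)+a_0(M).
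\end{equation}
Here $C_A>0$, the product is taken in increasing order of $p$,
\[
\delta_p(M)=\lim_{j\to\infty}p^{-jd}\,\#\{v\bmod p^j:\ v^{\mathsf T}Av\equiv M\ (\mathrm{mod}\ p^j)\},
\]
and $\sum a_0(M)\ex(Mz)$ is a cusp form of weight $(d+1)/2$ with real character.

Put $a(M)=a_0(\tau M)$. Then $\Theta(z)=\sum a(M)\ex(Mz)$ is again a cusp form of weight $(d+1)/2$, on some $\Gamma_0(N)$ with $4\mid N$ and with a real character $\chi_0$. For half-integral weight this is \cite[Proposition 1.5]{Sh1}. Write $b(n)=a(n^2)$.

\subsection{The local densities}\label{sec:genus}
Multiplying $M$ by the square of a $p$-adic unit does not change $\delta_p(M)$. So $\delta_p(\tau n^2)$ depends only on the valuation $v_p(n)$. Put
\[
\beta_p(0)=\delta_p(\tau),\qquad\beta_p(i)=\delta_p(\tau p^{2i})-p^{1-d}\delta_p(\tau p^{2i-2})\quad(i\ge1).
\]
Taking $M=\tau n^2$ in \eqref{eq:siegel} and convolving with $\mu$, we get
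\[
r^*(n)=C_A\tau^{(d-1)/2}\,n^{d-1}\prod_p\beta_p(v_p(n))+(\mu*b)(n).
\]

For $i\ge1$, the solutions of $v^{\mathsf T}Av=\tau p^{2i}$ with $v\equiv0\pmod p$ have density $p^{1-d}\delta_p(\tau p^{2i-2})$. So $\beta_p(i)\ge0$ is the density of the solutions with $v\not\equiv0\pmod p$. At such a $v$ the gradient $2Av$ has valuation at most $\kappa_p=v_p(2\det A)$. By Hensel's lemma this density can be computed modulo $p^{2\kappa_p+1}$. Hence $\beta_p(i)$ is constant for $i\ge\kappa_p+1$.

Let $S$ be the set of primes dividing $2\tau\det A$. For $p\notin S$, the formulas for the number of points on a quadric over $\mathbb F_p$ \cite[Theorems 6.26 and 6.27]{LN} give the following, for all $i\ge1$. If $d$ is even, then with $\chi(p)=\big(\frac{(-1)^{d/2}\tau\det A}p\big)$,
\[
\beta_p(0)=1+\chi(p)p^{-d/2},\qquad\beta_p(i)=\beta_p(0)\big(1-\chi(p)p^{-d/2}\big).
\]
If $d$ is odd, then with $\chi(p)=\big(\frac{(-1)^{(d+1)/2}\det A}p\big)$,
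\[
\beta_p(0)=1-\chi(p)p^{-(d+1)/2},\qquad\beta_p(i)=\beta_p(0)\big(1+\chi(p)p^{-(d-1)/2}\big).
\]
The product $\prod_{p\notin S}\beta_p(0)$ converges to a positive number. For $d=2$ this holds because $-\tau\det A<0$, so that $\chi$ is nonprincipal.

Let $f$ be the multiplicative function supported on the squarefree integers with no prime factor in $S$, with $f(p)=(-1)^{d+1}\chi(p)$ for $p\notin S$. Put $h_1(m)=f(m)m^{-\lfloor d/2\rfloor}$. Define $h_0$ by
\[
(1*h_0)(n)=C_A\tau^{(d-1)/2}\prod_{p\notin S}\beta_p(0)\prod_{p\in S}\beta_p(v_p(n)).
\]
Each $\beta_p$ is eventually constant, so $h_0$ is supported on finitely many integers, all composed of primes in $S$. With $h=h_0*h_1$ we obtain
\begin{equation}\label{eq:rstar}
r^*(n)=n^{d-1}(1*h)(n)+(\mu*b)(n),\qquad h(m)\ll m^{-\lfloor d/2\rfloor}.
\end{equation}

Put $c_Q=\frac1d\sum_mh(m)/m$. The function $1*h_0$ is periodic and nonnegative. By Hensel's lemma it is positive at the height of any rational point of the ellipsoid. So its mean value $\sum h_0(m)/m$ is positive. The Euler product for $\sum h_1(m)/m$ is also positive. Hence $c_Q>0$.

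If $d=2$ or $3$, Theorem \ref{thm:saw} gives
\[
\sum_{m\le T}h(m)\psi\Big(\frac Tm\Big)=\sum_kh_0(k)\sum_{m\le T/k}\frac{f(m)}m\psi\Big(\frac{T/k}m\Big)\ll\cL(T).
\]
If $d\ge4$, then $h(m)\ll m^{-2}$. So \eqref{eq:EM} yields
\begin{equation}\label{eq:genus}
\sum_{n\le T}n^{d-1}(1*h)(n)-c_QT^d=
\begin{cases}
O(T^{d-1}\cL(T)),&d=2,3,\\[2pt]
-T^{d-1}\sum_{m\ge1}h(m)\psi(T/m)+O(T^{d-2}\log T),&d\ge4.
\end{cases}
\end{equation}

\subsection{The cusp form}
It remains to estimate $E(T)=\sum_{n\le T}(\mu*b)(n)$. We use four known facts.

\begin{itemize}
\item[(F1)] The coefficients of a cusp form of integral weight $k\ge2$ are $O(n^{(k-1)/2+\eps})$ \cite{De}.
\item[(F2)] Let $d$ be even, let $\sum a'(n)\ex(nz)$ be a cusp form of weight $(d+1)/2$, level $N$ and character $\chi_0$, and put $\chi_1=\chi_0\cdot(\frac{-4}{\cdot})^{d/2}$. Then the numbers
\[
\tilde a(n)=\sum_{m\mid n}\chi_1(m)m^{d/2-1}a'(n^2/m^2)
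\]
are the coefficients of a cusp form of weight $d$, provided $d\ge4$. The same holds for $d=2$ if the form is orthogonal to the unary theta series $\sum_{n\ge1}\vartheta(n)n\,\ex(jn^2z)$ in its space, where $\vartheta$ is an odd Dirichlet character and $j\ge1$ \cite{Sh1,Ci}.
\item[(F3)] The coefficients of a cusp form of weight $2$ on $\Gamma_0(N)$ satisfy $\sum_{n\le X}\tilde a(n)\ll X^{5/6+\eps}$. This follows by partial summation from the classical bound $O(X^{1/3+\eps})$ for sums of normalized coefficients of a newform; see \cite[Proposition 1.1]{FI}.
\item[(F4)] The symmetric square $L$-function of a holomorphic newform, normalized to have critical line $\Re s=\frac12$ and with finitely many Euler factors removed, is holomorphic in $\Re s\ge\frac34$ apart from at most a simple pole at $s=1$. It grows at most polynomially there as $|\Im s|\to\infty$ \cite{Sh2,GJ}.
\end{itemize}

For $d\ge3$, (F1) and (F2) give $b(n)\ll n^{(d-1)/2+\eps}$, and hence
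\begin{equation}\label{eq:point}
(\mu*b)(n)\ll n^{(d-1)/2+\eps}.
\end{equation}

\emph{The case $d\ge4$.} By \eqref{eq:point}, $E(T)\ll T^{(d+1)/2+\eps}\le T^{d-3/2+\eps}$.

\emph{The case $d=3$.} The form $\Theta$ is a linear combination of forms $\phi(jz)$, where $j\mid N$ and $\phi$ is a newform of weight $2$, real character and level dividing $N$. Let $\lambda$ denote the normalized coefficients of $\phi$, extended by zero to non-integers. Then $b(n)/n$ is a linear combination of the functions $\lambda(n^2/j)$, which are $O(n^\eps)$. By the Hecke relations,
\[
\sum_{n\ge1}\frac{\lambda(n^2/j)}{n^s}=\frac{L^{(N)}(s,\operatorname{sym}^2\phi)}{\zeta^{(N)}(2s)}\prod_{p\mid N}\ \sum_{i\ge0}\frac{\lambda(p^{2i-v_p(j)})}{p^{is}},
\]
where the superscript removes the Euler factors at $p\mid N$. The finite product and $1/\zeta^{(N)}(2s)$ are holomorphic and bounded in $\Re s\ge\frac34$. So this series has the properties in (F4).

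Apply Perron's formula truncated at height $U$, and shift the contour to $\Re s=\frac34$, using the Phragm\'en--Lindel\"of principle on the horizontal segments. For some constants $c$ and $C$ this gives
\[
\sum_{n\le X}\lambda(n^2/j)=cX+O\big(X^{1+\eps}/U+X^{3/4}U^C\big).
\]
This is $O(X)$ when $U$ is a small power of $X$. Hence $\sum_{n\le X}b(n)\ll X^2$, and
\[
E(T)\ll\sum_{m\le T}(T/m)^2\ll T^2 .
\]

\emph{The case $d=2$.} Write $\Theta$ as a linear combination of unary theta series plus a form orthogonal to them. The coefficient of $\ex(n^2z)$ in a unary theta series vanishes unless $j=i^2$ and $i\mid n$, and it then equals $\vartheta(n/i)\,n/i$. So by (F2),
\begin{equation}\label{eq:b2}
b(n)=n\,\eta(n)+(\mu\chi_1*\tilde a)(n).
\end{equation}
Here $\eta:\Z\to\mathbb C$ is odd and periodic, say of period $R$, and the $\tilde a(n)$ are the coefficients of a cusp form of weight $2$. The character $\chi_0$ is even, as always in half-integral weight. So $\chi_1$ is real and odd, and in particular nonprincipal.

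Checking prime powers shows that $|\mu*\mu\chi_1|\le1*\chi_1$. Also $\sum_{m\le X}(1*\chi_1)(m)\ll X$, since $\chi_1$ is nonprincipal. By (F3), the second term of \eqref{eq:b2} contributes to $E(T)$ at most
\[
O\Big(\sum_{m\le T}(1*\chi_1)(m)\,(T/m)^{6/7}\Big)=O(T).
\]

For the first term, summing an arithmetic progression gives
\[
\sum_{\substack{n\le X\\n\equiv c\ (R)}}n=\frac{X^2}{2R}-X\psi\Big(\frac{X-c}R\Big)+O(R).
\]
Since $\eta$ is odd, $\sum_{c=1}^R\eta(c)=0$. So the first term of \eqref{eq:b2} contributes
\[
-T\sum_{c=1}^R\eta(c)\sum_{m\le T}\frac{\mu(m)}m\,\psi\Big(\frac{T/R}m-\frac cR\Big)+O(T).
\]
The terms with $T/R<m\le T$ add $O(1)$ to each inner sum, and Theorem \ref{thm:saw} bounds the rest. Thus $E(T)\ll T\cL(T)$.

Together with \eqref{eq:rstar} and \eqref{eq:genus}, these three cases prove the upper bounds and the asymptotic formula in Theorem \ref{thm:main}.

\subsection{The lower bounds}
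The function $\Delta_Q$ jumps by $r^*(n)$ at $T=n$, so it suffices to find large values of $r^*$. Fix $n_0$, composed of primes in $S$, with $(1*h_0)(n_0)>0$. If $n=n_0n_1$ and $n_1$ has no prime factor in $S$, then
\[
(1*h)(n)=(1*h_0)(n_0)\prod_{p\mid n_1}\big(1+f(p)p^{-\lfloor d/2\rfloor}\big).
\]
For $d\ge4$ this is $\gg1$, so $r^*(n)\gg n^{d-1}$ for large such $n$, by \eqref{eq:rstar} and \eqref{eq:point}.

For $d=2,3$, let $n_1$ be the product of the primes $p\le Y$ with $f(p)=1$, and let $Y\to\infty$. Then $\log n\ll Y$. Mertens' theorem in arithmetic progressions gives
\[
(1*h)(n)\gg(\log Y)^{1/2}\gg(\log\log n)^{1/2}.
\]
If $d=3$ and $\det Q$ is a square, then $f(p)=1$ for all $p\notin S$, and the exponent $\frac12$ becomes $1$. In view of \eqref{eq:point}, this settles $d=3$.

For $d=2$, \eqref{eq:rstar}, \eqref{eq:b2} and (F1) give
\[
\frac{r^*(n)}n=(1*h)(n)+u(n)+O(n^{-1/2+\eps}),\qquad u(n)=\sum_{m\mid n}\frac{\mu(m)}m\,\eta(n/m).
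\]
Fix a prime $p_0\notin S$ with $p_0\equiv-1\pmod R$, and omit it from $n_1$. Since $\eta$ is odd, $u(np_0)=-(1+1/p_0)u(n)$. So $\Re u(n')\ge0$ for some $n'\in\{n,np_0\}$. For this $n'$ we have $r^*(n')\gg n'(\log\log n')^{1/2}$. This completes the proof of Theorem \ref{thm:main}.\qed

\end{document}
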